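\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}[pro]{Lemma}
\newtheorem{defi}[pro]{Definition}
\newtheorem{remark}[pro]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\e}[1]{\!\cdot\!10^{-#1}}
\numberwithin{equation}{section}

\title{The Ground State of the Seven-Dimensional Coulomb Gas\\ Is Not a Lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Rougerie and Serfaty showed that the microscopic structure of Coulomb ground states is governed, in any dimension, by a renormalized jellium energy. They recorded the common belief that this energy is minimized by a lattice, which is now known in dimensions $2$, $8$ and $24$. We prove that it is false in dimension $7$: the periodic set $D_7^+$, which has two points per cell, has strictly lower energy than every Bravais lattice. Consequently, almost no blow-up limit of the ground states of the confined gas in $\R^7$ is a lattice. The proof does not search through the $27$-dimensional space of lattices. It supplements the linear programming method with an inequality specific to lattices, which comes from Poisson summation with harmonic weights and from the integrality of the pairing between a lattice and its dual.
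\end{abstract}

\tableofcontents

\section{Introduction}

Consider $n$ equal classical charges in $\R^d$, $d\ge3$, held together by an external potential $V$. In the mean-field scaling their energy is
\begin{equation}\label{Hn}
H_n(x_1,\dots,x_n)=\sum_{i\ne j}w(x_i-x_j)+n\sum_{i=1}^nV(x_i),\qquad w(x)=|x|^{2-d},
\end{equation}
where $-\Delta w=c_d\delta_0$ with $c_d=(d-2)|\mathbb S^{d-1}|$. For large $n$ the minimizers are distributed according to the equilibrium measure $\mu_0$, which minimizes $I[\mu]=\iint w(x-y)\,d\mu\,d\mu+\int V d\mu$ among probability measures. Rougerie and Serfaty \cite{RS}, following the planar work of Sandier and Serfaty \cite{SS}, obtained the next term:
\begin{equation}\label{expansion}
\min H_n=n^2I[\mu_0]+n^{2-2/d}\,\frac{\alpha_d}{c_d}\int\mu_0^{2-2/d}+o(n^{2-2/d}).
\end{equation}
Here $\alpha_d$ is the minimum of the \emph{renormalized energy} $\W$, the energy per unit volume of an infinite system of point charges in a uniform background of density one. They also proved that ground states, observed at the interparticle scale around a typical point, converge to minimizers of $\W$.

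This leaves open what these minimizers are. The conjecture discussed in \cite[Section 1]{RS}, which goes back to Wigner \cite{Wig} for $d=3$, is that they are lattices. In this paper a \emph{lattice} is always a Bravais lattice, that is, a discrete subgroup of full rank. If the conjecture held, $\alpha_d$ would be given by the minimum of an Epstein zeta function.

\medskip

The conjecture is true in each dimension where $\alpha_d$ has been determined. Petrache and Serfaty \cite{PS} deduced it for $d=8$ and $24$ from the universal optimality of the $E_8$ and Leech lattices \cite{CKMRV}. The planar logarithmic case is settled in the recent preprints \cite{OAI,MS}. In dimensions $3$ and $4$ the best \emph{lattice} has recently been identified \cite{MN,QCHL,LW}, but it has not been compared with general configurations.

There are also reasons for doubt. Cohn and Kumar \cite{CK2} showed that in dimensions $5$ and $7$ certain non-lattice packings improve on the densest lattice for the Gaussian interaction at low density. In that regime the comparison is decided by counting near neighbors in densest packings, which gives no information on a long-range force. The simulations of Cohn, Kumar and Sch\"urmann \cite{CKS} suggest that in $\R^7$, over a wide range of densities, the Gaussian ground state is
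\begin{equation}\label{D7}
D_7^+=D_7\cup\Big(D_7+\big(\tfrac12,\dots,\tfrac12\big)\Big),\qquad D_7=\Big\{x\in\Z^7:\ \sum_ix_i\text{ is even}\Big\}.
\end{equation}
This set has density one. It is not a lattice, because it contains $(\frac12,\dots,\frac12)$ but not $(1,\dots,1)$. We take this competitor from \cite{CKS} and prove that, for the Coulomb interaction,
\begin{equation}\label{boxed}
\boxed{\ \alpha_7\le\W(D_7^+)<\inf\big\{\W(L):\ L\subset\R^7\text{ a lattice of covolume }1\big\}.\ }
\end{equation}
To our knowledge this is the first dimension in which the Coulomb ground state is proved not to be a lattice. In particular, no proof of Wigner's conjecture can rest only on properties that the Coulomb kernel has in all dimensions.

\medskip

Computing $\W(D_7^+)$ is easy, and the difficulty is to bound $\W(L)$ from below for all $L$. In dimension $3$ one can subdivide the five-dimensional space of lattices \cite{SaSt,MN}, but here there are $27$ parameters. The linear programming method of Cohn, Elkies and Kumar \cite{CE,CK1} has no such limitation. However, its bounds hold for all configurations, including $D_7^+$, so on its own it cannot give \eqref{boxed}.

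We therefore need a property that lattices have and $D_7^+$ lacks. We use the fact that $u\cdot v$ is an integer for $u\in L$ and $v$ in the dual lattice $L^*$, so that $(u\cdot v)^4-(u\cdot v)^2$ vanishes whenever $|u||v|<2$. Venkov \cite{Ven} used this polynomial to study lattices whose shortest vectors form a spherical $4$-design. We have no design hypothesis. It is replaced by the observation that, for suitable Gaussian weights, Poisson summation turns the defect from being a design into a sum of squares.

Let us also say what is not proved. We do not show that $D_7^+$ is a minimizer, we do not identify the best lattice, and we have nothing new to say about $d=3$. The weaker conjecture that $\W$ always has a \emph{periodic} minimizer remains open.

\section{Statement of main results}

\subsection{The renormalized energy}

We recall the definitions of \cite[Section 2.1]{RS}. For $m>0$, the class $\overline{\mathcal A}_m$ consists of the gradient fields $\bE$ such that
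\[
-\operatorname{div}\bE=c_d\Big(\sum_{x\in X}N_x\delta_x-m\Big)
\]
for a discrete set $X$ and positive integers $N_x$. Let $\bE_\eta$ be the field obtained by spreading each charge over a ball of radius $\eta$ with a fixed radial profile. Then
\[
\W(\bE)=\liminf_{\eta\to0}\W_\eta(\bE),\qquad
\W_\eta(\bE)=\limsup_{R\to\infty}\frac1{(2R)^d}\int_{[-R,R]^d}|\bE_\eta|^2-m\kappa_dw(\eta),
\]
where $\kappa_dw(\eta)$ is the self-energy of one smeared charge. The minimum of $\W$ on $\overline{\mathcal A}_1$ is $\alpha_d$. The dilation that maps $\overline{\mathcal A}_1$ to $\overline{\mathcal A}_m$ multiplies $\W$ by $m^{2-2/d}$.

Let $X$ be a union of $N$ distinct cosets $a_i+\Gamma$ of a lattice $\Gamma$ of covolume $N$. We write $\W(X)$ for the energy of the field $\bE_X\in\overline{\mathcal A}_1$ that has unit charges on $X$ and derives from a periodic potential. By \cite[Proposition B.3]{RS},
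\begin{equation}\label{periodic}
\W(X)=\frac{c_d^2}N\sum_{i\ne j}G(a_i-a_j)+c_d^2\lim_{x\to0}\Big(G(x)-\frac{w(x)}{c_d}\Big),
\end{equation}
where $G$ is the mean-zero solution of $-\Delta G=\delta_0-1/N$ on $\R^d/\Gamma$.

\subsection{Main result: lattices are not optimal}

From now on $d=7$, so that $c_7=16\pi^3/3$. It is convenient to define the \emph{reduced energy} $\En(X)$ by
\begin{equation}\label{reduced}
\W(X)=\frac{64\pi^5}9\Big(\En(X)-\frac75\Big).
\end{equation}

\begin{theo}[\textbf{A periodic set below all lattices}]\label{th1}\mbox{}\\
Every lattice $L\subset\R^7$ of covolume one satisfies
\[
\En(L)>0.167,\qquad\text{whereas}\qquad\En(D_7^+)<0.16691.
\]
In particular $\W(L)\ge\W(D_7^+)+0.19\ge\alpha_7+0.19$.
\end{theo}

The size of the gap is surely not optimal: the natural lattice candidate $E_7$, scaled to covolume one, has $\En\approx0.174$.

The proof is by contradiction and has the following steps.
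\begin{itemize}
\item By Ewald summation, $\En(L)$ is a rapidly convergent sum over $L$ and $L^*$. Heuristically, it can be as small as $\En(D_7^+)$ only if most short vectors of both lattices have squared length near $1.87$. For two such vectors $z=|u|^2|v|^2$ is near $3.5$.
\item We form a weighted sum $\cS$ of $(u\cdot v)^4-(u\cdot v)^2$ over $L\times L^*$. We show that $\cS$ is at least the value it would take if the directions of $u$ and $v$ were independent and uniform. That average is $z(z-3)/21$, which is positive for $z>3$.
\item By integrality, only pairs with $z\ge4$ contribute to $\cS$, and if $z$ is near $4$ they must be almost parallel. This gives an upper bound on $\cS$.
\item The two bounds yield a linear constraint on the distribution of lengths in $L$ and $L^*$. We add it to the linear programming bound and conclude with an explicit polynomial of degree $11$.
\end{itemize}
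No computer search is involved. The numerical input consists of values of elementary functions and Taylor coefficients of explicit polynomials, which are listed so that they can be rechecked.

\subsection{Consequences for the Coulomb gas}

Assume, as in \cite{RS}, that $V$ is continuous and tends to $+\infty$ at infinity, that the support $\Sigma$ of $\mu_0$ has $C^1$ boundary, and that on $\Sigma$ the density $\mu_0$ is $C^1$, bounded, and at least $\underline m>0$.

Given $(x_1,\dots,x_n)$, choose $x$ uniformly in $\Sigma$ and blow up the electric field by the factor $n^{1/7}$ around $x$. Let $P_n$ be the law of the resulting pair $(x,\bE)$. By \cite[Theorem 2]{RS}, for minimizers of $H_n$ the sequence $P_n$ has limit points, and each of them minimizes
\[
\widetilde\W(P)=\frac{|\Sigma|}{c_7}\int\W(\bE)\,dP(x,\bE)
\]
among admissible laws. The minimum is $\xi_7=c_7^{-1}\alpha_7\int\mu_0^{12/7}$. Of admissibility we only need that $x$ is uniform in $\Sigma$ and that $\bE\in\overline{\mathcal A}_{\mu_0(x)}$ almost surely. We call $\bE$ a \emph{lattice field} if its charges are simple and form a translate of a lattice.

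\begin{coro}[\textbf{Microscopic limits of ground states are not lattices}]\label{cor}\mbox{}\\
In dimension $7$, every admissible law $P$ satisfies
\begin{equation}\label{gap}
\widetilde\W(P)\ge\xi_7+0.19\,\frac{|\Sigma|\,\underline m^{12/7}}{c_7}\,P(\bE\text{ is a lattice field}).
\end{equation}
If $P$ is a limit point of $P_n$ for minimizers of $H_n$, then $P(\bE\text{ is a lattice field})=0$.
\end{coro}

The lattice is allowed to depend on the blow-up point, so polycrystals made of large lattice grains are excluded as well. The bound \eqref{gap} can also be inserted in the large deviation estimate of \cite[Theorem 4]{RS} for Gibbs measures at low temperature.

\subsection{Organization of the paper}

Section \ref{sec3} contains the Ewald formula, the bound for $D_7^+$ and a priori estimates for lattices of low energy. The sum $\cS$ is bounded from below in Section \ref{sec4} and from above in Section \ref{sec5}. The main results are proved in Section \ref{sec6}. The elementary inequalities used along the way are verified in Appendices \ref{appA} and \ref{appB}.

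\section{Ewald formula and a priori bounds}\label{sec3}

\subsection{The energy of periodic configurations}

For $X$ as in \eqref{periodic} and $t>0$, set
\[
\theta_X(t)=\frac1N\sum_{i,j}\sum_{\gamma\in\Gamma}e^{-\pi t|a_i-a_j+\gamma|^2},\qquad\theta_X^*(t)=t^{-7/2}\theta_X(1/t).
\]
By Poisson summation, $\theta_X^*-1$ decays exponentially at infinity, and $\theta_L^*=\theta_{L^*}$ for a lattice $L$ of covolume one. The next formula is classical, see e.g.\ \cite{SaSt}.

\begin{lem}[\textbf{Ewald formula}]\label{ewald}\mbox{}\\
We have
\[
\En(X)=\int_1^\infty(\theta_X(t)-1)\,t^{3/2}dt+\int_1^\infty(\theta_X^*(t)-1)\,dt.
\]
\end{lem}

\begin{proof}
We have $w(x)=\frac{4\pi^2}3\int_0^\infty e^{-\pi t|x|^2}t^{3/2}dt$ and
\[
c_7G(x)=\frac{4\pi^2}3\int_0^\infty\Big(\sum_{\gamma\in\Gamma}e^{-\pi t|x+\gamma|^2}-\frac{t^{-7/2}}N\Big)t^{3/2}dt.
\]
Indeed, both sides have mean zero and Fourier coefficient $4\pi/(3N|\xi|^2)$ at $\xi\in\Gamma^*\setminus\{0\}$. Thus \eqref{periodic} becomes
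\[
\W(X)=\frac{64\pi^5}9\int_0^\infty\big(\theta_X(t)-1-t^{-7/2}\big)t^{3/2}dt.
\]
Split the integral at $t=1$ and change $t$ into $1/t$ on $(0,1)$. The pure powers contribute $-1-\frac25$, and the claim follows from \eqref{reduced}.
\end{proof}

A vector $u$ with $y=\pi|u|^2$ contributes $h(y)e^{-y}$ to the first integral, where, after two integrations by parts,
\[
h(y)=\frac1y+\frac3{2y^2}+\frac3{4y^3}\int_0^\infty\Big(1+\frac sy\Big)^{-1/2}e^{-s}ds.
\]
The last integral is at most $1$, and by Jensen's inequality it is at least $(1+1/y)^{-1/2}\ge2y/(2y+1)$. Hence
\begin{equation}\label{hbounds}
\frac1y+\frac3{2y^2}\le\frac1y+\frac{3(y+1)}{y^2(2y+1)}\le h(y)\le\frac1y+\frac3{2y^2}+\frac3{4y^3}.
\end{equation}

\begin{lem}[\textbf{The energy of the competitor}]\label{competitor}\mbox{}\\
We have $\En(D_7^+)<0.16691$.
\end{lem}

\begin{proof}
In terms of Jacobi's functions with nome $e^{-\pi t}$, the set $X=D_7^+$ has $\theta_X=\frac12(\vartheta_2^7+\vartheta_3^7+\vartheta_4^7)$. Jacobi's transformation fixes $\vartheta_3$ and exchanges $\vartheta_2$ and $\vartheta_4$. Hence $\theta_X^*=\theta_X$, which is the formal self-duality of \cite{CKS}. At $t=1$ we have $\vartheta_3=1.08643481\ldots$ and $\vartheta_2=\vartheta_4=2^{-1/4}\vartheta_3$, so $\theta_X(1)<1.424455$.

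Each point has $64$ neighbors at squared distance $7/4$ and $84$ at squared distance $2$. All the others are at squared distance at least $15/4$. Since $64e^{-7\pi/4}=0.2621328\ldots$ and $84e^{-2\pi}=0.1568651\ldots$, the others contribute less than $0.005458$ to $\theta_X(1)$. By \eqref{hbounds}, $h(y)+1/y$ is at most the decreasing function $2/y+3/(2y^2)+3/(4y^3)$. Evaluating this function at $7\pi/4$, $2\pi$ and $15\pi/4$ gives
\[
\En(X)\le0.262133\cdot0.41793+0.156866\cdot0.35933+0.005458\cdot0.18104<0.16691.\qedhere
\]
\end{proof}

\subsection{Poisson summation with harmonic weights}

Let $L$ be a lattice of covolume one. We always write
\[
u\in L,\quad v\in L^*,\qquad y=\pi|u|^2,\quad y'=\pi|v|^2.
\]
For a function $f$ on $(0,\infty)$ we set
\[
\mu(f)=\sum_{u\ne0}f(y)e^{-y},\qquad\nu(f)=\sum_{v\ne0}f(y')e^{-y'},\qquad\sigma=\frac{\mu+\nu}2,\qquad\delta=\frac{\mu-\nu}2.
\]
Lemma \ref{ewald} then reads
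\begin{equation}\label{EL}
\En(L)=\mu(h)+\nu(1/y).
\end{equation}

For $a>0$, let $\F_a$ be the linear involution on polynomials defined by
\[
\F_a(y^j)=\sum_{i=0}^j(-1)^i\binom ji\frac{\Gamma(a+j)}{\Gamma(a+i)}\,y^i.
\]
It multiplies the Laguerre polynomial $L_j^{(a-1)}(2y)$ by $(-1)^j$. We call $f$ \emph{$a$-even} if $\F_af=f$ and \emph{$a$-odd} if $\F_af=-f$. For instance, $1$ and $(y-\frac{a+1}2)^2$ are $a$-even, and $y-\frac a2$ is $a$-odd.

Let $Y$ be a homogeneous harmonic polynomial of even degree $\ell$, and let $a=\frac72+\ell$. The Hecke--Bochner formula \cite[Chapter IV]{SW} and Poisson summation give, for every polynomial $f$,
\begin{equation}\label{poisson}
\sum_{v\in L^*}Y(v)f(y')e^{-y'}=(-1)^{\ell/2}\sum_{u\in L}Y(u)(\F_af)(y)e^{-y}.
\end{equation}
For $\ell=0$ this says that
\begin{equation}\label{radial}
\delta(f)=0\quad\text{if $f$ is $\tfrac72$-even},\qquad\sigma(f)=-f(0)\quad\text{if $f$ is $\tfrac72$-odd}.
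\end{equation}

\subsection{Lattices of low energy}

\begin{lem}[\textbf{A priori bounds}]\label{apriori}\mbox{}\\
Assume that $\En(L)\le0.167$. Then
\begin{gather}
\theta_L(1)=\theta_{L^*}(1)\le1.433,\qquad\theta_L(\tfrac43),\ \theta_{L^*}(\tfrac43)\le1.101,\label{ap1}\\
2.42\le\sigma(y)\le2.51,\qquad13.5\le\sigma(y^2)\le15.8.\label{ap2}
\end{gather}
\end{lem}

\begin{proof}
Let $M=\mu(1)=\nu(1)=\theta_L(1)-1$. The polynomials $y-\frac74$ and $y^3-\frac{33}4y^2+\frac{99}8y$ are $\frac72$-odd, so
\begin{equation}\label{moments}
\sigma(y)=\tfrac74(1+M),\qquad\sigma(y^3)=\tfrac{33}4\sigma(y^2)-\tfrac{99}8\sigma(y).
\end{equation}
Put $\rho=\sigma(y^2)/\sigma(y)$. By Cauchy--Schwarz, $\sigma(y)/M\le\rho$ and $\rho^2\le\sigma(y^3)/\sigma(y)=\frac{33}4\rho-\frac{99}8$. Thus $\rho\le6.28$ and $M\ge1.75/4.53>0.3863$. Since $(y-\frac94)^2$ is $\frac72$-even,
\[
\mu\big((y-\tfrac94)^2\big)=\nu\big((y-\tfrac94)^2\big)=(\rho-\tfrac92)\sigma(y)+\tfrac{81}{16}M\le(4.03)^2M.
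\]
Hence $\mu(y),\nu(y)\le6.28M$. Jensen's inequality and \eqref{hbounds} now give $\nu(1/y)\ge0.0615$ and $\mu(h)\ge0.0762$. By \eqref{EL} it follows that
\[
\mu(h)\le0.1055,\qquad\nu(1/y)\le0.0908.
\]
We have $y^2e^{-y/3}\le\min(1.104\,y,\,4.873)\le0.95(y+\frac32)$. Thus $e^{-y/3}\le1.104/y$ and $e^{-y/3}\le0.95\,h(y)$, and both $\mu(e^{-y/3})$ and $\nu(e^{-y/3})$ are below $0.101$. This is the second part of \eqref{ap1}.

Next, the inequality of arithmetic and geometric means gives
\[
\frac1y+0.037y\ge0.3847,\qquad h(y)+0.037y\ge\Big(\frac1y+0.025y\Big)+\Big(\frac3{2y^2}+0.012y\Big)\ge0.4296.
\]
With \eqref{EL} and \eqref{moments} we get $0.167\ge0.8143M-0.1295(1+M)$, so $M\le0.433$. Finally, \eqref{ap2} follows from \eqref{moments} and $\sigma(y)^2/M\le\sigma(y^2)\le6.28\,\sigma(y)$.
\end{proof}

\section{Lower bound on the pair sum}\label{sec4}

\begin{defi}[\textbf{The pair sum}]\mbox{}\\
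Let $\ep=0.018$ and
\[
p(y)=1-\frac{(y-4.25)^2}{64}=\frac{(12.25-y)(y+3.75)}{64}.
\]
We set
\[
\cS=\sum_{u\in L}\sum_{v\in L^*}\big((u\cdot v)^4-(u\cdot v)^2\big)\big(p(y)p(y')+\ep\big)e^{-y-y'}.
\]
\end{defi}

The weight $p$ is $\frac{15}2$-even and vanishes near the expected position of the second shell of neighbors. The constant $\ep$ is what makes the terms of degree two below nonnegative.

\begin{pro}[\textbf{Positivity of the angular terms}]\label{lower}\mbox{}\\
For a signed measure $\lambda$ put
\[
J(\lambda)=\lambda(y^2p)^2-3\pi^2\lambda(yp)^2+\ep\big(\lambda(y^2)^2-3\pi^2\lambda(y)^2\big).
\]
Every lattice of covolume one in $\R^7$ satisfies $21\pi^4\cS\ge J(\sigma)$.
\end{pro}

\begin{proof}
Write $k=u\cdot v$ and $z=|u|^2|v|^2=yy'/\pi^2$. The kernels
\[
Z_2=k^2-\frac z7,\qquad Z_4=k^4-\frac6{11}zk^2+\frac{z^2}{33}
\]
are positive multiples of the zonal harmonics of degrees $2$ and $4$. So $Z_\ell=\sum_iY_{\ell,i}(u)Y_{\ell,i}(v)$ for finitely many real homogeneous harmonic polynomials $Y_{\ell,i}$ of degree $\ell$. With $c=6/(11\pi^2)$,
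\begin{equation}\label{zonal}
k^4-k^2=Z_4+(c\,yy'-1)Z_2+\frac{z^2}{21}-\frac z7.
\end{equation}
Let $T_\ell[f]$ be the vector with components $\sum_uY_{\ell,i}(u)f(y)e^{-y}$, and let $T_\ell^*[f]$ be the same sum over $L^*$. We treat the three parts of \eqref{zonal} in turn.

\medskip\noindent
\emph{Step 1: degree four.} Since $1$ and $p$ are $\frac{15}2$-even, \eqref{poisson} gives $T_4^*[1]=T_4[1]$ and $T_4^*[p]=T_4[p]$. The contribution to $\cS$ is $|T_4[p]|^2+\ep|T_4[1]|^2\ge0$.

\medskip\noindent
\emph{Step 2: degree two.} Write $T=T_2$, and let $f=f_e+f_o$ be the decomposition into $\frac{11}2$-even and $\frac{11}2$-odd parts. By \eqref{poisson},
\[
T[f]\cdot T^*[f]=|T[f_o]|^2-|T[f_e]|^2.
\]
With $g=y-\frac{11}4$, a direct computation gives
\[
y_e=\tfrac{11}4,\quad y_o=g,\qquad p_e=1-\frac{(y-\frac{13}4)^2+2}{64},\quad p_o=\frac g{32},\qquad(yp)_e=\tfrac{11}4\Big(p_e+\frac1{64}\Big).
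\]
Put $c'=(\frac{11}4)^2c<\frac12$. The contribution to $\cS$ is
\[
c\,|T[(yp)_o]|^2+\Big(\ep c-\frac1{1024}\Big)|T[g]|^2+|T[p_e]|^2-c'\Big|T[p_e]+\frac{T[1]}{64}\Big|^2+\ep(1-c')|T[1]|^2.
\]
We have $\ep c>0.00099>1/1024$. The last three terms add up to at least $(\frac\ep2-\frac1{4096})|T[1]|^2$. So this contribution is nonnegative too.

\medskip\noindent
\emph{Step 3: degree zero.} Since $\mu(f)\nu(f)=\sigma(f)^2-\delta(f)^2$, the remaining contribution is $(J(\sigma)-J(\delta))/(21\pi^4)$. The polynomials $y^2-\frac92y$ and $(y-\frac92)yp+\frac{45}{256}y$ are $\frac72$-even. By \eqref{radial},
\[
\delta(y^2)=\tfrac92\delta(y),\qquad\delta(y^2p)=\tfrac92\delta(yp)-\tfrac{45}{256}\delta(y).
\]
Using $(r+s)^2\le1.4r^2+3.5s^2$ and $3\pi^2>29.6$, we find
\[
J(\delta)\le(28.35-29.6)\,\delta(yp)^2+(0.109-9.35\,\ep)\,\delta(y)^2\le0.\qedhere
\]
\end{proof}

For lattices of low energy, $J(\sigma)$ can be replaced by a linear expression. Set
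\begin{equation}\label{R}
R(y)=y\,p(y)(27y-136.5)+\ep\,y(30y-146).
\end{equation}

\begin{lem}[\textbf{Linearization}]\label{linear}\mbox{}\\
If $\En(L)\le0.167$, then $J(\sigma)\ge\sigma(R)-25.82$.
\end{lem}

\begin{proof}
By \eqref{moments}, $64\,\sigma(yp)=58.3125\,\sigma(y)+0.25\,\sigma(y^2)$. So $\sigma(yp)\in[2.25,2.35]$ by \eqref{ap2}. More precisely, the proof of Lemma \ref{apriori} gives $\sigma(y)\ge\frac74\cdot1.3863>2.426$, whence $\sigma(yp)\ge2.26$.

For $s\in[s_1,s_2]$ we have $s^2\le(s_1+s_2)s-s_1s_2$. We apply this on $[2.26,2.35]$ and on $[2.42,2.51]$. As $3\pi^2<29.61$, we obtain
\[
3\pi^2\sigma(yp)^2\le136.5\,\sigma(yp)-157.25,\qquad3\pi^2\sigma(y)^2\le146\,\sigma(y)-179.8.
\]
Moreover $\sigma(y^2p)^2\ge27\sigma(y^2p)-182.25$ and $\sigma(y^2)^2\ge30\sigma(y^2)-225$. The constants add up to $-25-45.2\,\ep>-25.82$.
\end{proof}

\section{Upper bound on the pair sum}\label{sec5}

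We now use that $u\cdot v$ is an integer. Set
\[
U(y)=\sum_{k\ge2}2k^2(k^2-1)e^{-k^2\pi^2/y}.
\]

\begin{lem}[\textbf{Sums over hyperplane sections}]\label{sections}\mbox{}\\
For $u\in L\setminus\{0\}$, $k\in\Z$ and $t>0$,
\begin{equation}\label{sec}
\sum_{v:\,u\cdot v=k}e^{-ty'}\le e^{-tk^2\pi^2/y}\,\theta_{L^*}(t),\qquad\sum_v(u\cdot v)^4e^{-ty'}\le\frac{8y^2}{e^2\pi^4t^2}\,\theta_{L^*}(t).
\end{equation}
\end{lem}

\begin{proof}
We use the standard fact (see \cite{Ban}) that a Gaussian sum over a translate of a lattice is at most the sum over the lattice itself. It holds because the periodized Gaussian has nonnegative Fourier coefficients.

The set $\{v:u\cdot v=k\}$ is either empty or a coset of $L^*\cap u^\perp$. On it, $y'=k^2\pi^2/y+\pi|v^\perp|^2$, where $v^\perp$ is the projection of $v$ on $u^\perp$. This gives the first bound.

Completing the square, the same fact gives $\sum_v\cosh(s\,u\cdot v)e^{-ty'}\le e^{s^2|u|^2/(4\pi t)}\theta_{L^*}(t)$. The second bound follows from $x^4\le2(4/e)^4\cosh x$ and the choice $s^2=8\pi t/|u|^2$.
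\end{proof}

Define
\[
q(y)=\begin{cases}0&\text{if }y\le5.47,\\0.038\,(y-5.47)^2&\text{if }5.47<y<9.5,\\0.035\,(y-5.47)^2&\text{if }y\ge9.5,\end{cases}
\]
and
\[
\varphi(y)=p(y)e^{y/3},\qquad b(y)=\frac{q(y)\,e^{16\pi^2/(3y)}}{24\cdot1.101},\qquad\psi=b\,\varphi.
\]
The next lemma is proved in Appendix \ref{appA}. Its second part divides the weight of a pair of short vectors between its two members.

\begin{lem}[\textbf{Two elementary inequalities}]\label{elementary}\mbox{}
\begin{enumerate}
\item We have $1.433\,U\le q+0.05$ on $(0,12.25]$ and $1.433\,U\le q$ on $[8.25,12.25]$.
\item If $0<y,y'\le8.25$ and $yy'\ge4\pi^2$, then $\varphi(y)\varphi(y')\le\psi(y)+\psi(y')$.
\end{enumerate}
\end{lem}

\begin{pro}[\textbf{Counting pairs}]\label{upper}\mbox{}\\
Let
\begin{equation}\label{Phi}
\Phi(y)=\begin{cases}(p(y)+0.009)\,q(y)+0.00045&\text{if }y<12.25,\\0.00015\,y^2(1-p(y))&\text{if }y\ge12.25.\end{cases}
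\end{equation}
If $\En(L)\le0.167$, then $\cS\le2\sigma(\Phi)$.
\end{pro}

\begin{proof}
Put $k=u\cdot v$ and $\omega(u,v)=k^2(k^2-1)e^{-y-y'}\ge0$. We bound each term of $\cS$ by an amount charged to $u$ plus an amount charged to $v$, treating $L$ and $L^*$ alike. It suffices to show that each $u\ne0$ receives at most $\Phi(y)e^{-y}$ in total. By \eqref{sec} and \eqref{ap1},
\begin{equation}\label{row}
\sum_v\omega(u,v)\le e^{-y}\min\big(1.433\,U(y),\ 0.016\,y^2\big).
\end{equation}

\smallskip\noindent
\emph{Step 1: the terms $\ep\,\omega$.} Charge one half to each vector. By \eqref{row} and Lemma \ref{elementary}, $u$ receives at most $0.009(q(y)+0.05)e^{-y}$ if $y<12.25$, and at most $0.000144\,y^2e^{-y}$ otherwise.

There remain the terms $p(y)p(y')\omega$. If exactly one of $y,y'$ is below $12.25$, the term is nonpositive and we discard it.

\smallskip\noindent
\emph{Step 2: $y,y'\ge12.25$.} Charge one half to each vector. With $s=y'-12.25$,
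\[
|p(y')|e^{-y'/2}=\tfrac1{64}e^{-6.125}(16s+s^2)e^{-s/2}\le0.00048.
\]
Also $\theta_{L^*}(\frac12)=2^{7/2}\theta_L(2)\le12.46$ by \eqref{ap1}. The second bound in \eqref{sec} with $t=\frac12$ shows that $u$ receives at most $0.00014\,|p(y)|\,y^2e^{-y}$. Together with Step 1, this proves the claim for $y\ge12.25$.

\smallskip\noindent
\emph{Step 3: $8.25\le\max(y,y')<12.25$.} Charge the term to the longer vector, or to either one in case of a tie. Since $0<p(y')\le1$, \eqref{row} and Lemma \ref{elementary} show that a vector $u$ with $8.25\le y<12.25$ receives at most $p(y)q(y)e^{-y}$.

\smallskip\noindent
\emph{Step 4: $y,y'<8.25$.} Here $|k|\le\sqrt{yy'}/\pi<3$. So $\omega\ne0$ forces $k=\pm2$ and $yy'\ge4\pi^2$. By Lemma \ref{elementary},
\[
p(y)p(y')\,\omega\le12\big(\psi(y)+\psi(y')\big)e^{-4(y+y')/3}.
\]
Charge the first summand to $u$ and the second to $v$. By \eqref{sec} with $t=\frac43$ and \eqref{ap1}, a vector $u$ with $y<8.25$ receives at most
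\[
24\,\psi(y)\,e^{-4y/3}\,e^{-16\pi^2/(3y)}\cdot1.101=p(y)q(y)e^{-y}.
\]
No vector is charged in both Steps 3 and 4. Adding Step 1 proves the claim for $y<12.25$.
\end{proof}

\section{Proof of the main results}\label{sec6}

Proposition \ref{lower}, Lemma \ref{linear} and Proposition \ref{upper} show that every lattice with $\En(L)\le0.167$ obeys the linear constraint
\begin{equation}\label{constraint}
\sigma(R)\le25.82+42\pi^4\sigma(\Phi).
\end{equation}

\begin{remark}
This is the point where lattices and $D_7^+$ differ. For the distance distribution of $D_7^+$, the left side of \eqref{constraint} is about $48.9$ and the right side about $44.5$.
\end{remark}

Following \cite{CE}, we build an auxiliary function from the Laguerre polynomials
\[
\ell_j(y)=L_j^{(5/2)}(2y)=\sum_{i=0}^j\binom{j+5/2}{j-i}\frac{(-2y)^i}{i!}.
\]
Define the $\frac72$-even polynomial $B$ and the $\frac72$-odd polynomial $Q$ by
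\begin{align*}
B&=0.0756-0.00115\,\ell_2+0.00005\,\ell_4-0.0000045\,\ell_6,\\
Q&=0.0672\,\ell_1-0.004475\,\ell_3+0.000441\,\ell_5-0.0000785\,\ell_7\\
&\qquad+0.00001287\,\ell_9-0.00000285\,\ell_{11}.
\end{align*}
These decimals are exact, and $Q(0)=0.1817645\ldots$ The following is proved in Appendix \ref{appB}.

\begin{lem}[\textbf{The auxiliary functions}]\label{certificate}\mbox{}\\
For all $y>0$,
\begin{gather}
B(y)\le\frac{3(y+1)}{y^2(2y+1)},\label{cert1}\\
S(y):=\frac2y+B(y)+Q(y)+0.00057\,R(y)-\frac73\Phi(y)\ge0.\label{cert2}
\end{gather}
\end{lem}

\begin{proof}[Proof of Theorem \ref{th1}]
Suppose that $\En(L)\le0.167$. By \eqref{hbounds} and \eqref{cert1}, $h\ge1/y+B$. By \eqref{radial}, $\mu(B)=\sigma(B)$ and $\sigma(Q)=-Q(0)$. Using \eqref{EL} and then \eqref{cert2}, we get
\[
\En(L)\ge\sigma\Big(\frac2y+B\Big)\ge Q(0)-0.00057\,\sigma(R)+\frac73\sigma(\Phi).
\]
Now $\Phi\ge0$ and $0.00057\cdot42\pi^4<2.332<\frac73$. So \eqref{constraint} gives
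\[
\En(L)\ge0.181764-0.00057\cdot25.82>0.16704,
\]
a contradiction. The bound for $D_7^+$ is Lemma \ref{competitor}. The last assertion follows from \eqref{reduced}, since $\frac{64\pi^5}9\cdot0.00009>0.19$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\bE\in\overline{\mathcal A}_1$ be a lattice field with $\W(\bE)<\infty$, with charges on $X=a+L$. Then $\W_\eta(\bE)<\infty$ for some $\eta\le1$. By \cite[Lemma 3.1]{RS} this forces the charges to have density one, so $L$ has covolume one.

The difference $\bE-\bE_X$ has harmonic components, and its mean square over large cubes is bounded. By the mean value property and Liouville's theorem it is a constant vector $\mathbf c$. The smeared periodic field has mean zero, so
\[
\W(\bE)=\W(L)+|\mathbf c|^2\ge\alpha_7+0.19.
\]
By scaling, lattice fields in $\overline{\mathcal A}_m$ have energy at least $m^{12/7}(\alpha_7+0.19)$, while all fields in that class have energy at least $m^{12/7}\alpha_7$. Integrating against $P$ with $m=\mu_0(x)$ gives \eqref{gap}. Limit points of minimizers satisfy $\widetilde\W(P)=\xi_7$, which proves the second statement.
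\end{proof}

\appendix

\section{Proof of Lemma \ref{elementary}}\label{appA}

\noindent\emph{Proof of Item 1.} The function $U$ is increasing, and it is convex on $(0,2\pi^2)$ because each of its terms is. We have the following upper bounds:
\[
\begin{array}{c|cccccccc}
y&5.5&6.5&7.5&8.25&8.5&9.5&10.5&12.25\\\hline
1.433\,U&0.0263&0.0795&0.1795&0.2917&0.3367&0.5572&0.8449&1.5186\\
1.433\,U-q&0.027&0.040&0.023&-0.0019&-0.012&-0.011&-0.040&-0.090
\end{array}
\]
At $9.5$ the bound holds for both one-sided values of $q$. The first column settles $y\le5.5$. Between two consecutive points, at distance $r$ from each other, $q$ is a parabola with leading coefficient at most $0.038$. By convexity of $U$, the function $1.433\,U-q$ exceeds the larger of its two end values by at most $0.038\,r^2/4$ there. Both claims follow.

\medskip\noindent\emph{Proof of Item 2.} Put $A=16\pi^2/3$ and $s=y-5.47$. On $(0,8.25]$ the function $\varphi$ is log-concave and increasing. On $(5.47,8.25]$ the function $b$ is log-concave, since $(\log b)''=2A/y^3-2/s^2<0$. We use the values
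\begin{equation}\label{values}
\begin{array}{c|ccccc}
y&5.57&2\pi&6.6&7.066&8.25\\\hline
\varphi<&6.23&7.60&8.25&9.24&11.74\\
b>&&4.13&5.34&6.29&6.55\\
\psi>&&31.4&&58.1&
\end{array}
\end{equation}
By symmetry we may assume $y\le y'$, so that $y'\ge2\pi$.

\smallskip\noindent
\emph{Step 1: the case $y\ge2\pi$.} By log-concavity, $b$ is at least the smaller of its end values on any interval. So \eqref{values} gives $b\ge\varphi/2$, that is $\psi\ge\varphi^2/2$, on $[2\pi,8.25]$. This proves the claim in this case.

\smallskip\noindent
\emph{Step 2: $\psi(y)\ge38.5\,(y-5.57)$ on $[5.57,2\pi]$.} On this interval $\psi/s^2$ is log-convex, because $2A/y^3>0.42$ and $(\log p)''>-0.05$. At $y=5.72$ its value is $92.78\ldots$ and its logarithmic derivative is $-1.3230\ldots$ Hence
\[
\psi\ge92.6\,s^2e^{-\frac43(s-\frac14)}.
\]
The function $s^2e^{-\frac43(s-\frac14)}/(s-0.1)$ has exactly two critical points on $(0.1,\infty)$: a minimum at $s=\frac14$, with value $\frac5{12}$, and a maximum at $s=\frac35$. At $s=0.82>2\pi-5.47$ it exceeds $0.43$. So it is at least $\frac5{12}$ in the relevant range, and $92.6\cdot\frac5{12}>38.5$.

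\smallskip\noindent
\emph{Step 3: $\psi$ is concave on $[2\pi,7.066]$.} On this interval $0<(\log\varphi)'<0.27$, and $\tau=As/y^2$ is increasing and less than $2$. Therefore
\[
\frac{s^2\psi''}\psi\le(2-\tau+0.27s)^2+\frac{2\tau s}y-2.
\]
On $[2\pi,6.6]$ we have $\tau\ge1.084$, $s\le1.13$ and $2\tau s/y\le0.468$. On $[6.6,7.066]$ we have $\tau\ge1.365$, $s\le1.596$ and $2\tau s/y\le0.761$. In both cases the right side is negative.

\smallskip\noindent
\emph{Step 4: the case $y<2\pi$.} By Step 2 it suffices to prove that
\[
K(y,y'):=38.5\,(y-5.57)_++\psi(y')-\varphi(y)\varphi(y')\ge0.
\]
As a function of $y$, $K$ decreases on $(0,5.57]$. It increases on $[5.57,2\pi]$, because there $\varphi'(y)\varphi(y')\le\frac13\cdot7.6\cdot11.74<38.5$.

If $y'\ge7.066$, then $K\ge K(5.57,y')=\varphi(y')\big(b(y')-\varphi(5.57)\big)>0$ by \eqref{values}.

If $y'\le7.066$, then
\[
y\ge4\pi^2/y'\ge\bar y:=11.7882-0.88\,y'>5.57,
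\]
since $4\pi\sqrt{0.88}>11.7882$. So $K(y,y')\ge K(\bar y,y')$. The product $\varphi(\bar y)\varphi(y')$ is log-concave in $y'$. At $y'=6.7$ it is less than $57.74$, and its logarithmic derivative lies in $(0,0.0027)$. It is therefore less than $57.8$ on $[2\pi,7.066]$, and
\[
K(\bar y,y')\ge38.5\,(\bar y-5.57)+\psi(y')-57.8.
\]
The right side is concave in $y'$ by Step 3. It exceeds $26.5+31.4-57.8>0$ at $y'=2\pi$ and $58.1-57.8>0$ at $y'=7.066$. \qed

\section{Proof of Lemma \ref{certificate}}\label{appB}

The computed coefficients below are correct to within one unit of their last displayed digit.

\medskip\noindent\emph{Proof of \eqref{cert1}.} The right side, which we call $r(y)$, equals $\frac3{2y^2}+\frac3{2y^2(2y+1)}$. It is positive, decreasing and convex. Subtracting $B$ from the tangent to $r$ at $y=5.9$ gives, with $t=y-6$,
\[
10^4(r-B)\ge1.00+1.27t+t^2\big(9.07-4.30t-0.277t^2+0.042t^3+0.004t^4\big).
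\]
The bracket is at least $9$ for $-6\le t\le0$ and at least $-0.7$ for $0\le t\le2$. So $B<r$ on $(0,8]$. With $t=y-10$,
\[
10^4B=-67.2-37.6t+26.9t^2-3.11t^3-1.52t^4-0.138t^5-0.004t^6.
\]
For $-2\le t\le0$ this is at most $142$, whereas $10^4r\ge10^4r(10)>157$. For $t\ge0$ it is negative, since $27t\le(12+3t^2)+(25+1.5t^3)$.

\medskip\noindent\emph{Proof of \eqref{cert2}.} We divide $(0,\infty)$ into six intervals, on each of which $\Phi$ is a polynomial. On each we choose a center $y_0$, put $t=y-y_0$, and use
\[
\frac2y=\frac2{y_0}\sum_{j=0}^{11}\Big(\frac{-t}{y_0}\Big)^j+\frac2y\Big(\frac t{y_0}\Big)^{12}.
\]
Dropping the last term shows that $S$ is at least the Taylor polynomial
\[
\sum_{j=0}^{11}a_jt^j=a_0+a_1t+t^2C(t),
\]
whose rational coefficients are as follows.

\begin{center}\footnotesize
\setlength{\arraycolsep}{3pt}
$\begin{array}{c|rrrrrr}
&\text{I}&\text{II}&\text{III}&\text{IV}&\text{V}&\text{VI}\\
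y&(0,5.47]&[5.47,8]&[8,9.5)&[9.5,12.25)&[12.25,18.5]&[18.5,\infty)\\
y_0&6&6&9&11&13.5&20\\\hline
a_0&0.025061&0.001123&0.02122&0.02387&0.02003&1.952\\
a_1&0.088709&-0.000264&-0.01544&0.01030&0.1037&-0.104\\
a_2&0.081608&0.001916&-0.02122&0.08521&0.3571&5.468\\
a_3&-0.002547&0.003771&-0.00214&0.05240&0.08301&3.804\\
a_4&-0.002191&-0.000806&0.00272&0.01094&-0.005296&1.103\\
a_5&-2.66\e4&-2.66\e4&8.22\e4&4.70\e4&-0.003261&0.1787\\
a_6&3.11\e5&3.11\e5&4.96\e5&-1.34\e4&-2.670\e4&0.0180\\
a_7&4.00\e6&4.00\e6&-6.85\e6&-1.74\e5&1.73\e5&1.18\e3\\
a_8&2.49\e7&2.49\e7&-8.8\e7&-1.2\e7&4.42\e6&5.05\e5\\
a_9&-7.39\e8&-7.39\e8&-5.2\e9&1.0\e7&3.21\e7&1.37\e6\\
a_{10}&4.3\e9&4.3\e9&3.7\e9&6.8\e9&1.09\e8&2.13\e8\\
a_{11}&-7.7\e{10}&-7.7\e{10}&1.4\e{10}&1.5\e{10}&1.5\e{10}&1.5\e{10}
\end{array}$
\end{center}

\noindent\emph{Interval I.} Put $s=-t\in(0,6)$. The terms of degrees $6$ to $11$ have a nonnegative sum, so
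\[
C\ge0.0816+0.0025s-0.0022s^2+0.00026s^3.
\]
For $s\le2$ the right side is concave and at least $0.079$, which exceeds $a_1^2/(4a_0)$. For $s\ge2$ it is at least $0.06$, so that $s^2C>a_1s$.

\smallskip\noindent\emph{Interval II.} For $-0.53\le t\le0$ we have $C\ge-0.0004$ and $a_1t\ge0$, so $S\ge0.001$. For $0\le t\le2$, the expressions $a_3+a_4t+a_5t^2$, $a_8+a_9t$ and $a_{10}+a_{11}t$ are positive. Hence $C>0$ and $S\ge a_0+2a_1>0$.

\smallskip\noindent\emph{Interval III.} Here $-1\le t\le\frac12$ and $C\ge-0.028$. The concave function $a_0+a_1t-0.028t^2$ is positive at both ends.

\smallskip\noindent\emph{Interval IV.} Here $|t|\le1.5$. We have $a_2+a_3t+a_4t^2\ge0.022$, and the other terms of $C$ total less than $0.003$ in absolute value. Thus $S\ge a_0-1.5a_1>0$.

\smallskip\noindent\emph{Interval V.} For $-1.25\le t\le0$ we have $C\ge0.24>a_1^2/(4a_0)$. For $0\le t\le5$ we have $C\ge a_2+a_3t+\dots+a_6t^4$. This polynomial is concave and exceeds $0.06$ at both ends, so $S\ge a_0$.

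\smallskip\noindent\emph{Interval VI.} For $-1.5\le t\le0$, grouping the terms of degree at least $4$ in consecutive pairs gives $C\ge5.46+3.81t+0.83t^2>0$, while $a_1t\ge0$. For $t\ge0$ we have $C\ge5.4>a_1^2/(4a_0)$. \qed

\end{document}
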